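\documentclass[11pt,oneside]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title[The Strauss problem for quasilinear wave equations]{\large The Strauss problem for quasilinear wave equations\\ \small The critical power is three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Small solutions of $g^{\alpha\beta}(u)\p_\alpha\p_\beta u=0$ in $\R^{3+1}$ are global by a theorem of Lindblad, and small solutions of $\Box u=|u|^p$ are global for $p>1+\sqrt2$ by a theorem of John. We show that the critical power for $g^{\alpha\beta}(u)\p_\alpha\p_\beta u=f(u)$ is $3$. For every metric, small solutions are global if $f$ vanishes to order $p>3$, or if $f$ is a defocusing cubic. For $f=|u|^p$ with $2<p\le3$, under a sign condition on the metric, every nonzero compactly supported datum of sufficiently small amplitude $\e$ has a finite lifespan $T_\e$. At $p=3$ we compute the limit of $\e\log T_\e/\log(1/\e)$ from the radiation field of the datum. No symmetry is assumed.
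\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Overview}
We study the scalar Cauchy problem
\begin{equation}\label{eq}
g^{\alpha\beta}(u)\p_\alpha\p_\beta u=f(u),\qquad (u,\p_tu)|_{t=2}=(\e\phi_0,\e\phi_1)
\end{equation}
in $\R^{3+1}$, where $\phi_0,\phi_1$ are smooth and supported in $\{|x|\le1\}$. The symmetric matrix $g$ is smooth on an open interval $\mathcal U\ni0$, with $g^{00}=1$, $(g^{ij})$ negative definite and $g(0)=\operatorname{diag}(1,-1,-1,-1)$. Put
\[
\kappa(\omega)=\tfrac12\,g'(0)^{\alpha\beta}\hat\omega_\alpha\hat\omega_\beta,\qquad \hat\omega=(1,-\omega),\quad\omega\in\Sp .
\]
The classical null condition is $\kappa\equiv0$, and we are interested in the case where it fails. The model is $\p_t^2-c(u)^2\Delta$, for which $\kappa=-c'(0)$.

The question is how fast $f$ must vanish at $0$ for small solutions to be global. The answer turns out to differ from the semilinear one. For $1+\sqrt2<p\le3$ the quasilinear term and the power $|u|^p$ each allow global solutions when taken alone, but together they can cause blow-up.

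\subsection{Known results}
For $\Box u=|u|^p$, John \cite{J79} proved small data global existence when $p>1+\sqrt2$ and blow-up when $1<p<1+\sqrt2$. This is the three dimensional case of the Strauss conjecture. Global existence above the same power persists on asymptotically Euclidean manifolds \cite{WY} and on slowly rotating black holes \cite{LMSTW}. In these results the metric does not depend on the solution.

For \eqref{eq} with $f=0$, global existence is due to Lindblad \cite{L92} for radial solutions of the model, to Alinhac \cite{A03} for the model without symmetry, and to Lindblad \cite{L08} in general. See \cite{DLY} for metrics that also depend on $\p u$. These equations are the basic scalar examples of the weak null condition \cite{LR}. Their asymptotics near the light cone were found by Deng and Pusateri \cite{DP} and by Yu \cite{Y1}. Yu \cite{Y2} and Luk, Oh and Yu \cite{LOY} described the interior, where the typical decay is only $t^{-1+C\e}$. For smooth $f=O(u^3)$, the general theory of \cite{L90} gives a lifespan of at least $\exp(c/\e)$. To our knowledge this was the best bound available for cubic $f$ when $\kappa\not\equiv0$, and the critical power was not known.

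Interactions between two non-linearities are better understood for semilinear equations. Han and Zhou \cite{HZ} and Hidano, Wang and Yokoyama \cite{HWY} determined the combined effect of $|\p_tu|^p$ and $|u|^q$. Hidano and Yokoyama \cite{HY} pointed out the difficulty that undifferentiated cubic terms cause for weak null systems, and found a two component system for which they are critical but allow global solutions. Kadar \cite[Section 6.3]{K} proved blow-up for a three component semilinear system by feeding a logarithmically growing source near the light cone into a cubic term. Section~\ref{sec:crit} contains a step of this kind, with growth produced by the spreading of characteristics.

\subsection{Limited regularity}
For $p$ near $3$ the function $|u|^p$ can be differentiated only three times. We must therefore work with three vector fields, whereas \cite{L08} uses fourteen. We take from \cite{A03,L08} the energy weight built from an approximate optical function, and from \cite{L08} the associated Hardy inequality and the ordering of the commutators. Two interpolation arguments replace the missing derivatives. One controls $f(u)$ by a pointwise bound on $u$ alone (Lemma~\ref{lem:f}). The other gives $C^1$ bounds along characteristics from an error that is small only in $C^0$ (Lemma~\ref{lem:w}).

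\subsection{Main results}
Let $T_\e$ be the supremum of all $T$ for which \eqref{eq} has a solution in $C([2,T);H^3)\cap C^1([2,T);H^2)$ with values in $\mathcal U$. Let $\phi$ be the free wave with data $(\phi_0,\phi_1)$. Define its radiation field $\Phi$ and a number $\lambda$ by
\[
\Phi(q,\omega)=\lim_{r\to\infty}r\phi(r+q,r\omega),\qquad \lambda=\max_{q,\omega}\kappa(\omega)\,\p_q\Phi(q,\omega).
\]
The function $\Phi$ is smooth, is supported in $1\le q\le3$, and vanishes identically only for zero data. The limit is also attained by the derivatives \cite[Section 6.2]{H}. If $\kappa\not\equiv0$ and the data are nonzero, then $\lambda>0$. Indeed, $\kappa\ne0$ on a dense set, and $\p_q\Phi(\cdot,\omega)$ takes both signs unless it vanishes identically.

\begin{definition}
For $p\ge3$, we say that $f$ \emph{has order $p$} if $f\in C^2(\mathcal U)$, $f''$ is locally Lipschitz, and $|f^{(k)}(u)|\le C|u|^{p-k}$ near $0$ for $0\le k\le3$ (almost everywhere when $k=3$).
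\end{definition}

\begin{theorem}[Stability results]\label{thm:exist}
Let $g$ be any metric as above.
\begin{enumerate}
\item[(a)] If $f$ has order $p>3$, then $T_\e=\infty$ for all small $\e$.
\item[(b)] The same holds if $f$ is smooth, $f(u)=O(u^3)$ and $f'''(0)<0$.
\item[(c)] If $f$ has order $3$ and $\lambda>0$, then $\displaystyle\liminf_{\e\to0}\frac{\e\log T_\e}{\log(1/\e)}\ge\frac2\lambda$.
\end{enumerate}
In (a) and (b), for any $\nu>0$ and all sufficiently small $\e$, we have $|u|\lesssim\e t^{-1+\nu}$ and $|\p u|\lesssim\e t^{-1}$.
\end{theorem}

\begin{definition}\label{def:mon}
Given $p$, we call $g$ \emph{monotone} if $\kappa\not\equiv0$ and there is a smooth $m>0$ with $m(0)=1$ such that, on all of $\mathcal U$, the matrix $(mg)'$ is positive semidefinite and $|\int_0^um|^p\le Cm(u)|u|^p$.
\end{definition}

\begin{theorem}[Instability results]\label{thm:blow}
Let $f=|u|^p$, let $g$ be monotone and let $(\phi_0,\phi_1)\ne0$.
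\begin{enumerate}
\item[(a)] If $p=3$, then $T_\e<\infty$ for all small $\e$, and
\[
\lim_{\e\to0}\frac{\e\log T_\e}{\log(1/\e)}=\frac2\lambda .
\]
\item[(b)] If $2<p<3$, then $T_\e\lesssim\e^{-2(p-1)/(3-p)}$ for all small $\e$.
\end{enumerate}
\end{theorem}

Even without monotonicity, the decay in Theorem~\ref{thm:exist}(a) cannot be extended to $p=3$ for any metric that violates the null condition.

\begin{theorem}[Loss of decay for general metrics]\label{thm:loss}
Let $\kappa\not\equiv0$ and $(\phi_0,\phi_1)\ne0$. Let $f=\pm|u|^3$, where the sign is that of $\kappa$ at a maximum point of $\kappa\p_q\Phi$. For any $A$ and all sufficiently small $\e$, \eqref{eq} has no global solution with $|u|\le A\e t^{-1+10^{-5}}$.
\end{theorem}

\begin{remark}[Monotone metrics]
The operator $\p_t^2-c(u)^2\Delta$ is monotone on $\mathcal U=\R$ if $c'\le0$, $c'(0)<0$ and $c$ lies between two positive constants; take $m=1/c$. In this case Theorem~\ref{thm:blow} gives a singularity of a uniformly hyperbolic equation. The same $m$ works for $c^2=1-u$ and for $c=1-u$ on $\mathcal U=(-\infty,1)$.

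Any $g$ with $\kappa>0$ on $\Sp$ is monotone on a small interval. By Finsler's lemma $g'(0)+\beta g(0)$ is positive definite for some $\beta$, and we take $m=1+\beta u$. When $\mathcal U\neq\R$, a finite lifespan includes the possibility that $u$ reaches $\p\mathcal U$. The substitution $u\mapsto-u$ gives the corresponding statements for $\kappa<0$ and $f=-|u|^p$.
\end{remark}

\begin{remark}[Scope]
Thus $3$ is the infimum of the orders $p$ for which small data global existence holds for all $g$ and all $f$. We do not classify every individual equation with $p\le3$. In particular, we do not treat $f=|u|^p$ with $\kappa\le0$, and we do not prove a lower bound matching Theorem~\ref{thm:blow}(b).
\end{remark}

\subsubsection*{Notation and coordinates}
We write $\Box=\p_t^2-\Delta$, $h=g-g(0)$, $x=r\omega$, $q=t-r$ and $s=\log t$. All solutions are supported in $\{q\ge1\}$, and pointwise estimates are meant on this set. The letter $Z$ stands for the scaling field $S=t\p_t+r\p_r$, a rotation $\Omega$, or a boost $t\p_i+x_i\p_t$. The letter $\Gamma$ stands for $Z$ or $\p$, and $\Gamma^{\le k}v$ collects all products of at most $k$ such fields applied to $v$. A norm without a subscript is that of $L^2(\R^3)$. We fix a smooth $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

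Constants, including the $C$ in $t^{C\e}$, may change from line to line. They may depend on all fixed parameters, but never on $\e$ or on the length of the time interval. The amplitude $\e$ is always chosen last.

\subsubsection*{Outlook}
Section~\ref{sec:formal} derives the exponents formally. Section~\ref{sec:tech} shows that a solution which decays almost like $t^{-1}$ stays regular, and describes it near the light cone. Section~\ref{sec:exist} recovers this decay and proves Theorem~\ref{thm:exist}. Section~\ref{sec:blow} proves the other two theorems.

\section{Finding the critical exponent}\label{sec:formal}
This section is heuristic, and no proof relies on it.

Near the light cone, $U=ru$ approximately solves H\"ormander's asymptotic equation
\[
\p_sU_q+\kappa UU_{qq}=0,
\]
in which $f$ does not appear. Along the characteristic starting at $q=\rho$, the slope $U_q$ keeps the value $\e\Phi_q(\rho,\omega)$, while neighbouring characteristics separate like $t^{\e\kappa\Phi_q}$. Hence $\int U_q^2\,dq\,d\omega\approx\e^2t^{\lambda\e}$.

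With $H(u)=\int_0^uh$, equation \eqref{eq} reads
\begin{equation}\label{div}
\Box u+\p_\alpha\p_\beta H^{\alpha\beta}(u)=Q+f(u),\qquad Q=g'(u)^{\alpha\beta}\p_\alpha u\,\p_\beta u .
\end{equation}
The source $Q\approx2\kappa r^{-2}U_q^2$ leaves a tail $|u|\approx\e^2t^{-1+\lambda\e}$ in the region $r\le t/2$. For $f=0$ this is made precise in \cite{LOY}. In that region a power is a perturbation as long as $t^2|u|^{p-1}\ll1$. This holds for all time if $p>3$. It fails at $t\approx\e^{-2(p-1)/(3-p)}$ if $p<3$, and it fails when $\e^2t^{\lambda\e}\approx1$ if $p=3$.

\section{Technical lemmas}\label{sec:tech}
For later use we allow a cut-off in the source. We consider
\begin{equation}\label{eqa}
g^{\alpha\beta}(u)\p_\alpha\p_\beta u=a(t,x)f(u),\qquad a\in C^\infty,\quad |Z^{\le3}a|\lesssim1,
\end{equation}
with the data of \eqref{eq}.

\subsection{Standard tools}
The usual iteration, bounded in the high norm and contracting in the energy norm (see \cite[Section 6.4]{H}), gives a unique local solution. It lies in $H^3\times H^2$ if $f=|u|^p$ with $p>2$, and in $H^4\times H^3$ if $f$ has order $3$. It continues as long as this norm is bounded and $u$ stays in a compact subset of $\mathcal U$. On any fixed time interval $u=\e\phi+O(\e^2)$ in this norm, together with the corresponding time derivatives.

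We call a covector $\xi$ future timelike if $g(\xi,\xi)>0$ and $g(\xi,dt)>0$. Finite speed of propagation will be used in the following form. Let $u$ solve \eqref{eq}, let $\bar u$ solve \eqref{eqa}, and let $\Theta$ be locally Lipschitz. Suppose that on $\{\Theta<c\}$ we have $a=1$ and $d\Theta$ is locally uniformly future timelike for $g(\bar u)$. Then $u=\bar u$ on $\{\Theta<c\}$ as long as both exist.

For $v$ supported in $\{q\ge1\}$ we have the following inequalities; see \cite{H,L08}:
\begin{gather}
q|\p v|\lesssim|Zv|\lesssim t|\p v|,\qquad \p_\alpha v=-\hat\omega_\alpha\p_rv+O(t^{-1}|Zv|)\quad(r\ge t/2),\label{vf}\\
|v|\lesssim t^{-1}q^{-1/2}\norm{\Gamma^{\le2}v},\qquad \norm{v/q}\lesssim\norm{\nabla v},\qquad r^{1/2}\norm{v(t,r\cdot)}_{L^4(\Sp)}\lesssim\norm{\nabla v}.\label{sob}
\end{gather}
The first two in \eqref{sob} are the Klainerman--Sobolev and Hardy inequalities. The third follows from $r^2\int v^4d\omega\le4\int|v|^3|\nabla v|\,dx$.

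Let $\Box^{-1}$ be the forward solution operator with zero data at $t=2$. It is positive, and for radial $G$ it is given by
\begin{equation}\label{radial}
\Box^{-1}G(t,r)=\frac1{2r}\iint_{t'-r'\le q\le t'+r'\le t+r}r'G(t',r')\,dr'dt' .
\end{equation}
Integrating in the variables $t'\pm r'$, as in \cite{J79}, we obtain
\begin{align}
|G|\le t^{-2}G_1(q)&\quad\Longrightarrow\quad|\Box^{-1}G|\lesssim t^{-1}\log(4t/q)\int_1^qG_1,\label{J1}\\
|G|\le t^{-5/2}q^{-1/2}&\quad\Longrightarrow\quad|\Box^{-1}G|\lesssim t^{-1}.\label{J2}
\end{align}
An additional increasing function of time in $G$ can be bounded by its value at time $t$.

\subsection{Bootstrap assumptions and the semilinear term}
Fix
\[
\delta=10^{-3},\qquad 0<\nu\le10^{-5},\qquad\eta=\nu/200,
\]
and any $A\ge4\sup_t(\norm{\p\Gamma^{\le3}\phi}+t\norm{\phi}_{L^\infty})$. For the rest of this section $f$ has order $3$, and $u$ is an $H^4$ solution of \eqref{eqa} on $[2,T]$, $T\ge4$, such that
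\begin{align}
E(t):=\norm{\p\Gamma^{\le3}u}&\le A\e t^\eta,\label{B1}\\
|u|&\le A\e t^{-1+\nu}.\label{B2}
\end{align}
From \eqref{vf}, \eqref{sob} and integration in $r$ we get
\begin{gather}
q^{-1}|\Gamma^{\le1}u|+|\p\Gamma^{\le1}u|+q|\p^2u|\lesssim\e t^{-1+\eta}q^{-1/2},\label{W1}\\
|\Gamma^{\le2}u|\lesssim\e t^{-1/2+\eta}\qquad(r\ge t/2),\label{W2}
\end{gather}
where \eqref{W2} uses $W^{1,4}(\Sp)\subset L^\infty$. Moreover
\begin{equation}\label{W3}
|\p u|\lesssim\e t^{-1+\nu}q^{-3/4}.
\end{equation}
For $q\le4$ this follows from \eqref{W1}. For $q\ge4$ we use $|\p_\alpha u|\lesssim\ell^{-1}\sup|u|+\ell\sup|\p^2u|$ on the segment of length $\ell=q^{3/4}/2$ in the direction $-\p_\alpha$.

\begin{lemma}\label{lem:f}
We have $\int_2^Tt^{1/10}\norm{\Gamma^{\le3}(af(u))}\,dt\lesssim\e^3$.
\end{lemma}
\begin{proof}
Divide $[2,T]$ into intervals $[t_1,t_2]$ with $2\le t_2/t_1\le4$. In this proof $\norm\cdot_k$ is the norm of $L^k([t_1,t_2]\times\R^3,dt\,dx/t)$. For $v$ supported in $r\le t$,
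\begin{equation}\label{GN}
\norm{Z^{\le1}v}_k^2\lesssim\norm v_{k_1}\norm{Z^{\le2}v}_{k_2},\qquad \frac2k=\frac1{k_1}+\frac1{k_2},\quad 2\le k<\infty.
\end{equation}
To see this, rescale to $t_1=1$. With smooth bounded coefficients, the fields $Z$ span the same space as $S$, the rotations, and the fields $t\p_i+x_i\p_t-x_iS/t$. Each of these other than $S$ is tangent to $\{t=\mathrm{const}\}$. For such a field $Y$, integration by parts in $x$ gives $\int|Yv|^k\lesssim\int|v||Yv|^{k-2}|Z^{\le2}v|$, and we apply H\"older's inequality. For $S$ we use the one dimensional Gagliardo--Nirenberg inequality on each segment $x/t=\mathrm{const}$, and then H\"older's inequality.

Put $N_j=\norm{Z^{\le j}u}_2$. Then $N_0\lesssim\e t_1^{1/2+\nu}$ by \eqref{B2}, and $N_4\lesssim\e t_1^{1+\eta}$ by \eqref{B1} and \eqref{vf}. Since $N_j^2\lesssim N_{j-1}N_{j+1}$ by \eqref{GN},
\[
N_3\lesssim N_0^{1/4}N_4^{3/4}\lesssim\e t_1^{7/8+\nu}.
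\]
Next put $D_j=\norm{Z^{\le j}u}_{6/j}$ for $0\le j\le3$, so that $D_3=N_3$. Again $D_j^2\lesssim D_{j-1}D_{j+1}$, whence $D_1^3+D_0D_1D_2\lesssim D_0^2D_3$. On $q\ge1$ we have $|\Gamma^{\le3}v|\lesssim|Z^{\le3}v|$, so
\[
|\Gamma^{\le3}(af(u))|\lesssim u^2|Z^{\le3}u|+|u||Zu||Z^{\le2}u|+|Zu|^3 .
\]
The norm $\norm\cdot_2$ of the right side is $O(D_0^2N_3)=O(\e^3t_1^{-9/8+3\nu})$. Each interval therefore contributes $O(\e^3t_1^{-1/40+3\nu})$, and these bounds are summable.
\end{proof}

\subsection{The wave zone}
For $t\ge t_0=100$ we regard $U=ru$ and $V=\chi(q/t^\delta)U$ as functions of $(s,q,\omega)$. In these coordinates $\p_q=-\p_r$ and $\p_s=tL$, where $L=\p_t+\p_r$.

\begin{lemma}\label{lem:asym}
For $t\ge t_0$ and $q\le t^\delta$ we have $|\p_sU_q+\kappa UU_{qq}|\lesssim\e t^{-1/3}$. For $t\ge t_0$ and all $q$,
\begin{gather}
\norm V_{C^{1,1/2}(\R\times\Sp)}+\norm{V_q}_{C^{1,1/2}(\R\times\Sp)}\lesssim\e t^{2\delta},\label{holder}\\
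|V|+q^{3/4}|V_q|+q^{-1/2}|\p_\omega V|+q^{1/2}|\p_\omega V_q|+q^{3/2}|V_{qq}|\lesssim\e t^\nu.\label{V0}
\end{gather}
\end{lemma}
\begin{proof}
We have $r\Box u=2t^{-1}\p_sU_q+L^2U-r^{-2}\Delta_\omega U$, and the last two terms are $O(t^{-1}|\Gamma^{\le2}u|)$. Two applications of \eqref{vf} give
\begin{equation}\label{second}
r\p_\alpha\p_\beta u=\hat\omega_\alpha\hat\omega_\beta U_{qq}+O(|\p\Gamma^{\le1}u|).
\end{equation}
Also $h(u)(\hat\omega,\hat\omega)=2\kappa U/t+O(u^2+q|u|/t)$. Multiplying \eqref{eqa} by $rt/2$, we find
\[
|\p_sU_q+\kappa UU_{qq}|\lesssim|\Gamma^{\le2}u|+t|u||\p\Gamma^{\le1}u|+(t^2u^2+tq|u|)|\p^2u|+t^2|u|^3 .
\]
For $q\le t^\delta$ this is $O(\e t^{-1/2+\eta})$, by \eqref{W1} and \eqref{W2}.

On $\{q\le2t^\delta\}$, the $H^3(dq\,d\omega)$ norm of $U_q=-u-r\p_ru$ is $O(E+t^{-1}\norm{\Gamma^{\le3}u})$, which is $O(E)$ by Hardy's inequality. Since $H^3\subset C^{1,1/2}$ in three variables and $U=\int_1^qU_q$, we get \eqref{holder}. Finally, \eqref{V0} follows from \eqref{B2}, \eqref{W1} and \eqref{W3}.
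\end{proof}

Let $s_0=\log t_0$. Define the characteristics $q=X(s,\rho,\omega)$ and the slope $w$ along them by
\begin{equation}\label{flow}
\p_sX=\kappa V(s,X,\omega),\quad X|_{s_0}=\rho,\qquad w=V_q(s,X,\omega),\qquad X_\rho=\exp\Big(\kappa\int_{s_0}^sw\Big).
\end{equation}
For $\rho\le1$ we have $X=\rho$ and $w=0$. By \eqref{V0}, $|X-\rho|\lesssim\e t^\nu$.

\begin{lemma}\label{lem:w}
For $\rho\ge1$ we have $|w|\lesssim\e\rho^{-2/3}$ and $|\p_\omega w|+\rho|\p_\rho w|\lesssim\e\rho^{-1/4}$.
\end{lemma}
\begin{proof}
Let $t_\rho=(4\rho)^{1/\delta}$, so that $t_\rho^\nu\lesssim\rho^{1/100}$.

\emph{Times $t\le t_\rho$.} Here $X\sim\rho$, and \eqref{V0} gives $|w|\lesssim\e t^\nu\rho^{-3/4}$. Hence $\int|w|\,ds\lesssim\e$ and $X_\rho\sim1$. The equation
\begin{equation}\label{Xom}
\p_s\p_\omega X=\kappa w\,\p_\omega X+(\p_\omega(\kappa V))(s,X,\omega)
\end{equation}
gives $|\p_\omega X|\lesssim\rho$. The chain rule and \eqref{V0} now yield $|\p_\omega w|+\rho|\p_\rho w|\lesssim\e t^\nu\rho^{-1/2}$. Both claims follow in this range.

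\emph{Times $t\ge t_\rho$.} Every characteristic with label $\rho'\le2\rho$ lies in $q\le t^\delta$. By Lemma~\ref{lem:asym},
\begin{equation}\label{ws}
|\p_sw(s,\rho',\omega)|\lesssim\e t^{-1/3}\qquad(\rho'\le2\rho,\ t\ge t_\rho).
\end{equation}
Integrating this proves the first claim for all $\rho$ and $t$. In particular $|w|\lesssim\e$ everywhere.

It follows from \eqref{holder}, \eqref{flow} and \eqref{Xom} that $X_\rho\lesssim t^{2\delta}$ and $|\p_\omega X|\lesssim\e t^{2\delta}$. Hence the compositions with $X$ of $V$, $V_q$ and their first derivatives have $C^{0,1/2}$ norms $O(\e t^{3\delta})$ in $(\rho,\omega)$. Gronwall's inequality for H\"older differences in \eqref{flow} and \eqref{Xom} gives $\norm{\p_{\rho,\omega}X}_{C^{0,1/2}}\lesssim t^{5\delta}$. Therefore $\norm{w(s)}_{C^{1,1/2}}\lesssim\e t^{7\delta}$.

On $(-\infty,2\rho]\times\Sp$ we have $\norm\cdot_{C^1}\lesssim\norm\cdot_{C^0}^{1/3}\norm\cdot_{C^{1,1/2}}^{2/3}$. Together with \eqref{ws}, this gives on that set
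\[
\norm{w(s')-w(s)}_{C^1}\lesssim\e t^{-1/9+5\delta}\le\e t^{-1/10}\qquad(s\le s'\le s+1,\ t\ge t_\rho).
\]
The sum over unit intervals in $s$ is $O(\e t_\rho^{-1/10})=O(\e\rho^{-2})$. This proves the second claim.
\end{proof}

From now on $\rho=\rho(s,q,\omega)$ also denotes the inverse of $X$, regarded as a function on spacetime. We set $\rho=q$ for $t\le t_0$. Note that $\rho=q$ also when $q\ge2t^\delta$. Lemma~\ref{lem:w} and \eqref{flow} give
\begin{equation}\label{rho}
t^{-C\e}\le\rho_q,\ \rho/q\le t^{C\e},\qquad|\p_\rho\log X_\rho|\lesssim\e s\rho^{-5/4},\qquad|\p_\omega X|\lesssim t^{C\e}\rho .
\end{equation}

\begin{lemma}[Sharp decay]\label{lem:sharp}
We have
\begin{gather}
|\p u|\lesssim\e t^{-1}\rho^{-2/3},\qquad|\p^2u|\lesssim\e t^{-1}(\rho_q\rho^{-5/4}+q^{-1}),\label{S1}\\
|\p\Gamma^{\le1}u|+q^{-1}|\Gamma^{\le1}u|\lesssim\e t^{-1+C\e}q^{-1/4}.\label{S2}
\end{gather}
Moreover, the covector $d\rho+C\e t^{-1-\nu/2}\rho^{1/4}dt$ is future timelike for $g(u)$.
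\end{lemma}
\begin{proof}
The bound for $\Gamma^{\le1}u$ follows from that for its derivative by integration in $r$. If $t\le t_0$ or $q\ge t^\delta$, then $\rho\sim q$ and $t^\nu\lesssim q^{1/100}$. In that case \eqref{W1} and \eqref{W3} give the other bounds.

Now let $t\ge t_0$ and $q\le t^\delta$. By \eqref{vf} and \eqref{W1},
\begin{equation}\label{first}
r\p_\alpha u=\hat\omega_\alpha w+O(\e t^{-1/2}).
\end{equation}
Since $U_{qq}=\rho_q\p_\rho w$, this and \eqref{second} prove \eqref{S1}. Each $Z$ is a combination of $\p_s$, $\p_\omega$ and $q\p_q$ with bounded coefficients, so
\[
r|\p\Gamma^{\le1}u|\lesssim|U_q|+|\p_sU_q|+|\p_\omega U_q|+q|U_{qq}|+|\Gamma^{\le2}u|.
\]
Here $\p_\omega U_q=\p_\omega w-U_{qq}\p_\omega X$. Also $|\p_sU_q|\lesssim q|U_{qq}|+\e t^{-1/3}$, by Lemma~\ref{lem:asym} and $|U|\lesssim\e q$. Thus \eqref{S2} follows from Lemma~\ref{lem:w}, \eqref{rho} and \eqref{W2}.

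For the last statement let $\xi=d\rho/\rho_q$. If $t\le t_0$ or $q\ge2t^\delta$, then $\xi=\hat\omega$. Otherwise $\xi=\hat\omega-\kappa Vt^{-1}dt+\zeta$, where $\zeta$ is angular and $|\zeta|\lesssim|\p_\omega X|/r\lesssim\e t^{-1+2\delta}$. In the latter case
\[
g(u)(\xi,\xi)=2\kappa(u-V/t)+O(\e t^{-3/2}).
\]
Hence $g(u)(\xi,\xi)$ is $O(\e t^{-3/2})$ for $q\le t^\delta$ and $O(\e t^{-1+\nu})$ for $q\ge t^\delta$. In all cases it is $O(\e t^{-1-\nu}q^{1/4})$. As $g(\xi,dt)\ge1/2$, the covector $\xi+C\e t^{-1-\nu}q^{1/4}dt$ is future timelike. Multiply by $\rho_q$ and use \eqref{rho}.
\end{proof}

\begin{lemma}[Spreading of characteristics]\label{lem:rate}
Let $\theta>0$. For small $\e$ we have $q\le2\rho\,t^{(\lambda+\theta)\e}$. If also $\theta<\lambda$, there is $T_\theta$ independent of $\e$ such that, for $t\ge T_\theta$,
\[
\kappa w\ge(\lambda-\theta)\e\quad\text{and}\quad X_\rho\ge\tfrac12t^{(\lambda-\theta)\e}\qquad\text{on }\ \mathcal O_\theta=\{(\rho,\omega):\kappa\Phi_q(\rho,\omega)>\lambda-\theta/2\}.
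\]
\end{lemma}
\begin{proof}
We claim that for each $\theta'>0$ there is $T'$ such that $|w-\e\Phi_q(\rho,\omega)|\le\theta'\e$ for $t\ge T'$ and small $\e$. By Lemma~\ref{lem:w}, this holds for $\rho\ge R$ if $R\ge3$ is large. For $\rho\le R$, take $T'\ge t_R$ so large that two things hold. First, by \eqref{ws}, $w$ varies by at most $\theta'\e/3$ after time $T'$. Second, $|\p_q(r\phi)-\Phi_q|\le\theta'/3$ at time $T'$. At this fixed time $u=\e\phi+O(\e^2)$ in $C^2$ and $X=\rho+O(\e)$, which proves the claim.

Now choose $\theta'\max|\kappa|\le\theta/2$ and use the formula for $X_\rho$ in \eqref{flow}. Times before $T'$ contribute a factor $1+O(\e)$.
\end{proof}

\subsection{Energy estimates}
Following \cite{A03,L08}, we use the weight
\[
\mu=\exp(\sigma\rho^{-1/4}),\qquad\sigma=C_*(1+\e\log t),\qquad\norm v_\mu=\norm{\mu^{1/2}v},
\]
with a large constant $C_*$. On $q\ge1$ we have $1\le\mu\lesssim t^{C\e}$.

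\begin{lemma}\label{lem:weight}
For $v$ supported in $q\ge1$,
\begin{gather}
\norm{(\rho_q\rho^{-5/4}+q^{-1})v}_\mu\lesssim\norm{\p v}_\mu,\label{hardy}\\
\norm{\p v(t)}_\mu\lesssim\norm{\p v(2)}+\int_2^t\Big(\frac\e{t'}\norm{\p v}_\mu+\norm{g^{\alpha\beta}(u)\p_\alpha\p_\beta v}_\mu\Big)dt'.\label{energy}
\end{gather}
\end{lemma}
\begin{proof}
Let $b=\rho_q\rho^{-5/4}$. By \eqref{rho}, $\p_q\log(b\mu)\le b(C\e s-\sigma/4)\le-b$ if $C_*$ is large. The inequality $\p_q\log(b\mu)\le-b$ also holds for $b=1/q$. In both cases $\p_r(b\mu r^2)\ge b^2\mu r^2$. Hence
\[
\int b^2v^2\mu r^2dr\le-2\int bv\,\p_rv\,\mu r^2dr,
\]
and \eqref{hardy} follows from the Cauchy--Schwarz inequality.

Let $P^\alpha=g^{\alpha\beta}\p_\beta v\,\p_tv-\frac12\delta^\alpha_0\,g(dv,dv)$. Then $P^0\sim|\p v|^2$, and $P^\alpha\xi_\alpha\ge0$ for future timelike $\xi$. By \eqref{S1},
\[
\p_\alpha P^\alpha=\p_tv\,g^{\alpha\beta}\p_\alpha\p_\beta v+O(\e t^{-1}P^0).
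\]
By Lemma~\ref{lem:sharp}, the covector $-d\log\mu=\frac\sigma4\rho^{-5/4}d\rho-\sigma'\rho^{-1/4}dt$ is future timelike up to a term $O(\e/t)\,dt$. Thus $P^\alpha\p_\alpha\mu\le C\e t^{-1}\mu P^0$. Integrating $\p_\alpha(\mu P^\alpha)$ gives \eqref{energy}.
\end{proof}

\begin{prop}\label{prop:E}
If \eqref{B1} and \eqref{B2} hold and $\e$ is small, then $E(t)\le\frac12A\e t^\eta$ on $[2,T]$.
\end{prop}
\begin{proof}
Write $\Gamma^I=\p^{k-j}Z^j$ with the translations on the left, and call $(k,j)$ the type of $I$. Number the ten types with $0\le j\le k\le3$ by $n=0,\dots,9$ in lexicographic order, so that $n\le5$ means $k\le2$. Reordering the fields only produces terms of lower type. Let $e_n$ be the sum of $\norm{\p\Gamma^Iu}_\mu$ over all types up to the $n$-th, and let $e_{-1}=0$.

Fix $I$ of the $n$-th type $(k,j)$. Commute $\Gamma^I$ through $\Box u=-h^{\alpha\beta}\p_\alpha\p_\beta u+af(u)$. Then $g^{\alpha\beta}\p_\alpha\p_\beta\Gamma^Iu$ is a linear combination of $\Gamma^{\le k}(af(u))$ and of terms
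\[
\Gamma^J(h(u))\,\p^2\Gamma^Ku,\qquad|J|+|K|\le k,\quad|K|<k .
\]
Together $J$ and $K$ contain at most $j$ fields $Z$, and at most $j-1$ if $J$ is empty. By Lemma~\ref{lem:f}, the semilinear terms contribute $O(\e^3)$ to \eqref{energy}. We estimate the other terms in $\norm\cdot_\mu$.

\emph{Terms with $|J|\le1$.} If $\Gamma^J=\p$, then \eqref{S1} gives the bound $\e t^{-1}e_n$. Otherwise $\p\Gamma^K$ has lower type than $I$, and $Z\Gamma^K$ has type at most that of $I$. Thus $\norm{\p^2\Gamma^Ku}_\mu\lesssim e_{n-1}$, and $\norm{q\,\p^2\Gamma^Ku}_\mu\lesssim e_n$ by \eqref{vf}. With \eqref{S2} we obtain the bound
\[
\e t^{-1+C\e}e_n^{3/4}e_{n-1}^{1/4}\lesssim\e t^{-1}(e_n+t^{C\e}e_{n-1}).
\]

\emph{Cubic terms.} For $|J|\ge2$ we have $\Gamma^J(h(u))=h'(u)\Gamma^Ju+O(|\Gamma u||\Gamma^{\le|J|-1}u|)$. By \eqref{vf} and \eqref{W1}, the product of the remainder with $\p^2\Gamma^Ku$ is at most
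\[
C\e^2t^{-2+2\eta}\big(|\p\Gamma^{\le2}u|+q^{-1}|\Gamma^{\le2}u|\big).
\]
Its norm is $O(\e^3t^{-3/2})$. It remains to treat $\Gamma^Ju\,\p^2\Gamma^Ku$ with $|J|\ge2$.

\emph{Terms with $K$ empty.} By \eqref{S1} and \eqref{hardy}, these are bounded by $\e t^{-1}e_n$.

\emph{Terms with $|J|=2$ and $|K|=1$.} These occur only for $n\ge6$. If $J$ contains a translation, \eqref{S2} gives the bound $\e t^{-1+C\e}e_5$. Otherwise put $v=\Gamma^Ju=Z^2u$ and $z=\p^2\Gamma^Ku$. On $r\le t/2$ we have $|z|\lesssim t^{-2}|\Gamma^{\le3}u|$, and $\dot H^1\subset L^6$ gives $\norm{vz}_{L^2(r\le t/2)}\lesssim t^{-3/2}E^2$.

On $r\ge t/2$ we use $\norm y_{L^4(\Sp)}^2\lesssim\norm y_{L^2(\Sp)}\norm{\Omega^{\le1}y}_{L^2(\Sp)}$. Integrating $\p_rv$ from $q=1$, we obtain
\[
q^{-1/2}\norm v_{L^4(\Sp)}\lesssim t^{-1}\norm{\p_rv}_{L^2(r^2dr;L^4(\Sp))}\lesssim t^{-1}(e_5E)^{1/2}.
\]
Since $\p\Omega\Gamma^K$ contains at most $j-1$ fields $Z$, we also have
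\[
\norm{q^{1/2}z}_{L^2(r^2dr;L^4(\Sp))}\lesssim\norm{qz}^{1/2}\norm{\Omega^{\le1}z}^{1/2}\lesssim(e_5e_{n-1})^{1/2}.
\]
So this region contributes $O(t^{-1+C\e}e_5(Ee_{n-1})^{1/2})$.

\emph{Conclusion.} By \eqref{energy} and Gronwall's inequality,
\[
e_n(t)\lesssim t^{C\e}\Big(\e+\int_2^t(t')^{-1+C\e}\big(\e e_{n-1}+\mathbf 1_{n\ge6}\,e_5(Ee_{n-1})^{1/2}\big)dt'\Big).
\]
Induction gives $e_5\lesssim\e t^{C\e}$. For $n\ge6$ it gives $e_n\lesssim\e t^{\gamma_n}$, where $\gamma_5=C\e$ and $\gamma_n=(\eta+\gamma_{n-1})/2+C\e$. Thus $E\lesssim e_9\lesssim\e t^{15\eta/16+C\e}$. This proves the claim for $t\ge T_0$, with $T_0$ independent of $\e$. For $t\le T_0$ the claim follows from $u=\e\phi+O(\e^2)$ and the choice of $A$.
\end{proof}

\section{Global existence}\label{sec:exist}
By Proposition~\ref{prop:E} and continuity, the solution extends over any time interval on which we can improve \eqref{B2}. Throughout this section we assume \eqref{B1} and \eqref{B2} on $[2,T]$. By \eqref{W1} and \eqref{J1},
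\begin{equation}\label{quasi}
|h^{\alpha\beta}\p_\alpha\p_\beta u|\lesssim\e^2t^{-2+2\eta}q^{-1},\qquad|u-\e\phi-\Box^{-1}(af(u))|\lesssim\e^2t^{-1+3\eta}.
\end{equation}

\subsection{Powers above three}
\begin{proof}[Proof of Theorem~\ref{thm:exist}(a)]
Take $a=1$ and $\nu\le(p-3)/p$. Then \eqref{B2} gives
\begin{equation}\label{goodsource}
|af(u)|\lesssim\e^3t^{-2}q^{-1}.
\end{equation}
By \eqref{J1} and \eqref{quasi}, $|u|\le\frac14A\e t^{-1}+C\e^2t^{-1+3\eta}$, which improves \eqref{B2}. The bound on $\p u$ is \eqref{S1}.
\end{proof}

\begin{lemma}\label{lem:cut}
Let $f$ have order $3$ and let $a=\chi\big((t^2-r^2)/(20t^{3/2})\big)$. For small $\e$, the solution of \eqref{eqa} is global and satisfies \eqref{B1} and \eqref{B2}.
\end{lemma}
\begin{proof}
We have $|Z^{\le3}a|\lesssim1$, and $a$ is supported in $q\le40\sqrt t$. Hence \eqref{goodsource} holds and the preceding proof applies.
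\end{proof}

\subsection{The lifespan for cubic terms}
\begin{prop}\label{prop:lower}
Let $f$ have order $3$, let $a=1$, and let $0<\theta<1$. Put $M(t)=\e^2t^{(\lambda+\theta)\e}$. For small $\e$, the solution exists and satisfies \eqref{B1} and \eqref{B2}, with $A/2$ in place of $A$, as long as $M(t)\le\e^\theta$.
\end{prop}
\begin{proof}
Fix $t_1\le T$, where $M(T)\le\e^\theta$. Write $M=M(t_1)$ and $B=B(t_1)=\sup_{t\le t_1}t|\Box^{-1}f(u)|$. We claim that
\begin{equation}\label{claim}
|u|\lesssim(\e+M+B)\,t^{-5/6}q^{-1/6}\qquad(t\le t_1).
\end{equation}
If $t\le t_0$ or $q\le t^{9/10}$, this follows from \eqref{quasi}.

Otherwise we use \eqref{div}. Since $H^{00}=0$, at most one time derivative falls on $H$. Commuting it with $\Box^{-1}$ produces a free wave with data supported in the unit ball. This wave and $\phi$ both vanish for $q>3$, so
\begin{equation}\label{rep}
u=\Box^{-1}Q+\Box^{-1}f(u)-\p_\alpha\p_\beta\Box^{-1}H^{\alpha\beta}(u)\qquad(q>3).
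\end{equation}
By \eqref{S1} and Lemma~\ref{lem:rate}, $|Q|\lesssim\e^2t^{-2}\min\{1,(t_1^{(\lambda+\theta)\e}/q)^{4/3}\}$. By \eqref{B2}, $|H(u)|\lesssim\e^2t^{-2+2\nu}$. Hence \eqref{J1} gives
\[
|\Box^{-1}Q|\lesssim Mt^{-1}\log(4t/q),\qquad|\Box^{-1}H(u)|\lesssim\e^2t^{2\nu}.
\]

Average \eqref{rep} against a smooth probability density at scale $\ell=t^{11/20}$, supported within distance $\ell/4$ of $(t,x)$ and at earlier times. On its support the values of $t$ and $q$ are comparable to those at $(t,x)$, and $q>3$. After two integrations by parts, the last term in \eqref{rep} has average $O(\ell^{-2}\e^2t^{2\nu})$. By \eqref{W3}, the average of $u$ differs from $u(t,x)$ by $O(\ell\e t^{-1+\nu}q^{-3/4})$. Both errors are $O(\e/t)$, since $q\ge t^{9/10}$. This proves \eqref{claim}.

Now \eqref{claim} and \eqref{J2} give $B\lesssim(\e+M+B)^3$. The function $B(t_1)$ is continuous and vanishes at $t_1=2$, and $\e+M$ is small. Therefore $B\lesssim(\e+M)^3\lesssim\e^2t_1^\eta$. Together with \eqref{quasi}, this improves \eqref{B2}.
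\end{proof}

It follows that $\e\log T_\e\ge\frac{2-\theta}{\lambda+\theta}\log(1/\e)$ for small $\e$. Letting $\theta\to0$ proves Theorem~\ref{thm:exist}(c).

\subsection{The defocusing cubic}
Beyond the time reached in Proposition~\ref{prop:lower}, the cubic term need not be a perturbation. We treat it as a large data problem, using the conformal inversion and the flux argument of J\"orgens \cite{Jo}. The point is to obtain a bound that is polynomial in the size of the quasilinear term.

\begin{proof}[Proof of Theorem~\ref{thm:exist}(b)]
After rescaling $u$, we may assume that $f=-u^3+f_1$ with $f_1=O(u^4)$. By Proposition~\ref{prop:lower}, it suffices to improve \eqref{B2} at an arbitrary time $T\ge\e^{-4/\nu}$. In this proof
\[
M=T^{3\eta},\qquad R=M^4 .
\]

\emph{Step 1: removing the forcing near the cone.} Let $\bar u=\vartheta(t)u$, where $\vartheta$ is smooth, vanishes near $t=2$ and equals $1$ for $t\ge3$. Extend $\bar u$ by zero to $t\le2$. Then $\Box\bar u+\bar u^3=F$, where $F=f_1(u)-h^{\alpha\beta}\p_\alpha\p_\beta u$ for $t\ge3$. By \eqref{B1}, \eqref{B2}, \eqref{vf} and \eqref{W1},
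\[
|F|\lesssim t^{-2+2\eta}q^{-1},\qquad\norm{q^{1/2}Z^{\le1}F}\lesssim t^{-1+2\eta}.
\]
Let $u_0=\Box^{-1}F$. By \eqref{J1}, $|u_0|\lesssim M/t$. Minkowski's inequality on $SO(3)$ shows that $\norm{\Box^{-1}G}_{L^2(\Sp)}\le\Box^{-1}\norm G_{L^2(\Sp)}$ for any $G$. So \eqref{radial} and the Cauchy--Schwarz inequality give
\[
r\norm{Z^{\le1}u_0}_{L^2(\Sp)}\lesssim\int_2^t(\log t')^{1/2}\norm{q^{1/2}Z^{\le1}F}\,dt'\lesssim M .
\]

Put $\chi_R=\chi(Rq/t)$, $u_1=\chi_Ru_0$ and $v=\bar u-u_1$. Then
\[
\Box v+v^3=G+O(|u_1|v^2+|u_1|^3),\qquad G=(1-\chi_R)F-[\Box,\chi_R]u_0 .
\]
The function $G$ is supported in $q\ge t/R$, where $|\p u_0|\lesssim Rt^{-1}|Zu_0|$. The preceding bounds therefore give $\norm{G}\lesssim R^2Mt^{-3/2}$.

\emph{Step 2: the conformal energy.} On $\{t>r\}$ use the variables $(\tau,z)=(-t,x)/(t^2-r^2)$, and write $\tilde v=(t^2-r^2)v$. The functions $\tilde u$, $\tilde u_0$, $\tilde u_1$ are obtained in the same way from $\bar u$, $u_0$, $u_1$. The map preserves the causal order, and
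\[
\Box_{\tau,z}\tilde v=(t^2-r^2)^3\Box v,\qquad d\tau\,dz=\frac{dt\,dx}{(t^2-r^2)^4},\qquad|\tau|+|z|=\frac1q,\qquad|\tau|-|z|=\frac1{t+r}.
\]
With $\tilde G=(t^2-r^2)^3G$, we thus have
\[
\Box\tilde v+\tilde v^3=\tilde G+O(|\tilde u_1|\tilde v^2+|\tilde u_1|^3).
\]
All these functions vanish for $\tau\le-1$. Moreover $|\tilde u_0|+|\tilde u_1|\lesssim M/|\tau|$, and $\tilde u_1$ is supported where $|\tau|-|z|\le4|\tau|/R$.

Let $(\tau_0,z_0)$ be the image of a point with $t\le T$ and $q\ge1$, so that $1/T\le|\tau_0|\le1$. Its solid backward light cone $\mathcal C$ lies in the image of $\{t\le T\}$. Set
\[
\mathcal E=\iint_{\mathcal C}|\p_\tau\tilde v|\,|\Box\tilde v+\tilde v^3|\,d\tau\,dz .
\]
Apply the energy identity with density $\frac12|\p\tilde v|^2+\frac14\tilde v^4$ to truncations of $\mathcal C$ and to its intersections with other solid backward cones. It bounds the following quantities by $C\mathcal E$:
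\begin{itemize}
\item $\int|\p_\tau\tilde v|^2dz$ on each time slice of $\mathcal C$;
\item $\int\tilde v^4dz$ on $\p\mathcal C$;
\item $\int\tilde v^4dz$ on each set $\mathcal C\cap\{|\tau|-|z|=\mathrm{const}\}$.
\end{itemize}
Divide $\mathcal C\cap\{\tau\ge-1\}$ into $O(\log T)$ dyadic slabs $\ell\le|\tau|\le2\ell$, with $\ell\ge|\tau_0|$. In the $L^2(d\tau\,dz)$ norm of one slab,
\[
\norm{\p_\tau\tilde v}_{L^2}\lesssim(\ell\mathcal E)^{1/2},\qquad\norm{\tilde u_1\tilde v^2}_{L^2}\lesssim\frac M\ell\Big(\frac{\ell\mathcal E}R\Big)^{1/2},\qquad\norm{\tilde u_1^3}_{L^2}\lesssim\frac{M^3}\ell .
\]
On the support of $G$ in this slab we have $q\sim1/\ell$ and $1/\ell\lesssim t\lesssim R/\ell$. Therefore
\[
\norm{\tilde G}_{L^2}=\norm{(t^2-r^2)G}_{L^2(dt\,dx)}\lesssim\ell^{-1}R^2M(\log R)^{1/2}\lesssim M^{10}/\ell .
\]
Summing over the slabs gives
\[
\mathcal E\lesssim M^{10}|\tau_0|^{-1/2}\mathcal E^{1/2}+M^{-1}(\log T)\,\mathcal E .
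\]
The last term can be absorbed because $T$ is large. Hence $\mathcal E\lesssim M^{20}/|\tau_0|$. Adding the contribution of $\tilde u_1$, we obtain
\begin{equation}\label{flux}
\int_{\p\mathcal C}\tilde u^4dz\lesssim M^{20}/|\tau_0| .
\end{equation}

\emph{Step 3: the pointwise bound.} Let $B=\sup_{t\le T}t|\bar u|$, and note that $t|\bar u|=|\tau||\tilde u|$. Kirchhoff's formula reads
\[
\tilde u(\tau_0,z_0)=\tilde u_0(\tau_0,z_0)-\frac1{4\pi}\int_{\p\mathcal C}\frac{\tilde u^3}{|z-z_0|}\,dz .
\]
Split the integral at $|z-z_0|=d$, where $d=M^{-24}|\tau_0|$. By \eqref{flux} and H\"older's inequality, the inner and outer parts are bounded by constant multiples of
\[
\frac B{|\tau_0|}\Big(\frac{M^{20}}{|\tau_0|}\Big)^{1/2}d^{1/2}\qquad\text{and}\qquad\Big(\frac{M^{20}}{|\tau_0|}\Big)^{3/4}d^{-1/4},
\]
respectively. Thus $B\lesssim M+M^{-2}B+M^{21}$. It follows that $B\lesssim T^{63\eta}\le T^{\nu/2}\le\e^2T^\nu$, which improves \eqref{B2} at time $T$.
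\end{proof}

\section{Blow-up results}\label{sec:blow}
\subsection{An upper bound valid for every solution}
We integrate the equation in space, as in Kato's argument \cite{Ka}. The resulting bound requires no smallness.

\begin{lemma}\label{lem:univ}
Let $f=|u|^p$, let $g$ be monotone, and put $\mathcal Q(t)=\int(mg)'(u)(du,du)\,dx$. If $T$ is finite and $4\le T\le T_\e$, then
\[
\inf_{T/2\le t<T}\mathcal Q(t)\lesssim T^{-(3-p)/(p-1)}.
\]
\end{lemma}
\begin{proof}
Multiplying \eqref{eq} by $m(u)$ gives
\[
\p_\alpha\p_\beta\int_0^umg^{\alpha\beta}=m(u)|u|^p+(mg)'(u)(du,du).
\]
Let $I(t)=\int\big(\int_0^um\big)dx$. By Definition~\ref{def:mon}, the support of $u$ and H\"older's inequality,
\[
I''\ge c\,t^{-3(p-1)}|I|^p+\mathcal Q .
\]
Fix a nonzero $\psi\ge0$ in $C_c^\infty(1/2,1)$ with $|\psi''|\lesssim\psi^{1/p}$, and integrate against $\psi(t/T)$. By Young's inequality,
\[
T^{-2}|I||\psi''|\le cT^{-3(p-1)}|I|^p\psi+CT^{-(3-p)/(p-1)}.
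\]
Hence $\int\psi(t/T)\mathcal Q\,dt\lesssim T\cdot T^{-(3-p)/(p-1)}$.
\end{proof}

The integrand of $\mathcal Q$ is nonnegative. To bound $\mathcal Q$ from below, it is therefore enough to know $u$ near the light cone. There we compare $u$ with the solution of a cut-off problem.

\subsection{The critical power}\label{sec:crit}
\begin{proof}[Proof of Theorem~\ref{thm:blow}(a)]
Let $\bar u$ be the global solution of Lemma~\ref{lem:cut}, and construct $\rho$, $X$ and $w$ from $\bar u$. Put $\Theta=\rho-t^{-\nu/2}$. On $\{\Theta<3\}$ we have $\rho\le4$. Thus $q\le4t^{C\e}\le10\sqrt t$, and so $a=1$ there. By Lemma~\ref{lem:sharp}, $d\Theta$ is locally uniformly future timelike on this set when $\e$ is small. Hence $u=\bar u$ on a neighbourhood of $\{\rho\le3\}$ for all $t<T_\e$.

Fix $0<\theta<\lambda$. The set $\mathcal O_\theta$ of Lemma~\ref{lem:rate} is open, nonempty, independent of $\e$, and contained in $\{1<\rho<3\}$. We have $(mg)'(0)(\hat\omega,\hat\omega)=2\kappa$, and in particular $\kappa\ge0$. By \eqref{first} and Lemma~\ref{lem:rate}, for $(\rho,\omega)\in\mathcal O_\theta$ and $t$ larger than a constant,
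\[
r^2(mg)'(u)(du,du)=2\kappa w^2+O(\e^2t^{-1/2})\gtrsim\e^2 .
\]
Since $dx=r^2X_\rho\,d\rho\,d\omega$, it follows that $\mathcal Q(t)\gtrsim\e^2t^{(\lambda-\theta)\e}$.

Lemma~\ref{lem:univ} now gives $\e^2(T/2)^{(\lambda-\theta)\e}\lesssim1$ for all large finite $T\le T_\e$. So $T_\e$ is finite, and
\[
\e\log T_\e\le\frac{2\log(1/\e)+C}{\lambda-\theta}.
\]
Let $\e\to0$ and then $\theta\to0$. The matching lower bound is Theorem~\ref{thm:exist}(c).
\end{proof}

\subsection{Powers below three}
Only two vector fields are available here, but we only need times that are polynomial in $1/\e$.

\begin{proof}[Proof of Theorem~\ref{thm:blow}(b)]
Fix $N>2(p-1)/(3-p)$ and $\gamma=\min\{1/(2N),(p-2)/2\}$. Let $\bar u$ solve \eqref{eqa} with $a=\chi((t^2-r^2)/(10t))$. This cut-off equals $1$ for $q\le5$ and vanishes for $q\ge20$. As a bootstrap assumption on a subinterval of $[2,\e^{-N}]$, suppose that $\norm{\p\Gamma^{\le2}\bar u}\le A\e$, with $A$ large. Then \eqref{sob} gives $|\p\bar u|+|\bar u|/q\lesssim\e/t$.

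For $r\ge t/2$, integration in $r$ and \eqref{sob} give
\[
\norm{\Gamma^{\le2}\bar u}_{L^2(\Sp)}\lesssim\e t^{-1}q^{1/2},\qquad\norm{\Gamma^{\le2}\bar u}_{L^4(\Sp)}\lesssim\e t^{-1/2}.
\]
By interpolation and Sobolev embedding on $\Sp$, there is $k>2$ such that
\[
|\Gamma^{\le1}\bar u|+\norm{\Gamma^{\le2}\bar u}_{L^k(\Sp)}\lesssim\e t^{-1+\gamma}q^{1/2}.
\]
The commutator terms in the equation for $\Gamma^{\le2}\bar u$ are bounded by
\[
|\Gamma^{\le1}\bar u||\p^2\Gamma^{\le1}\bar u|+|\Gamma^2\bar u||\p^2\bar u|,
\]
and $q|\p^2\Gamma^{\le1}\bar u|\lesssim|\p\Gamma^{\le2}\bar u|$. Their $L^2$ norm on $r\ge t/2$ is thus $O(\e^2t^{-1+\gamma})$; for the second term we use $H^1(\Sp)\subset L^{2k/(k-2)}(\Sp)$. On $r\le t/2$ their norm is $O(\e^2/t)$, because $\norm{\Gamma^{\le1}\bar u}_{L^\infty}$, $\norm{\Gamma^2\bar u}_{L^6}$ and $\norm{\p\Gamma^{\le1}\bar u}_{L^3}$ are all $O(\e)$. By Hardy's inequality,
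\[
\norm{\Gamma^{\le2}(a|\bar u|^p)}\lesssim\e^pt^{-(p-1)(1-\gamma)},
\]
which is integrable in time.

Since $\e^2t^\gamma\le\e^{3/2}$, the ordinary energy inequality closes the bootstrap on $[2,\e^{-N}]$. The same bounds give $\norm{\p(\bar u-\e\phi)}\lesssim\e^{3/2}$ on this interval.

If $C_1$ is large, the function $\Theta=q+C_1\e\log t$ has future timelike differential on $\{\Theta<4\}$. Hence $u=\bar u$ for $q\le3$ and $t<T$, where $T=\min\{T_\e,\e^{-N}\}$. The free wave $\phi$ is supported in $q\le3$, so
\[
\e^{-2}\mathcal Q(t)\ge\int(mg)'(0)(d\phi,d\phi)\,dx-C\e^{1/2}.
\]
As $t\to\infty$, the integral tends to $2\iint\kappa\Phi_q^2\,dq\,d\omega>0$. Since $T\to\infty$ as $\e\to0$, we have $\mathcal Q\gtrsim\e^2$ on $[T/2,T)$. Lemma~\ref{lem:univ} gives $T\lesssim\e^{-2(p-1)/(3-p)}$. By the choice of $N$, this forces $T=T_\e$ for small $\e$.
\end{proof}

\subsection{Metrics without a sign}
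\begin{proof}[Proof of Theorem~\ref{thm:loss}]
Replacing $u$ by $-u$ if necessary, we may assume that $f=|u|^3$ and that $\kappa(\omega_0)>0$ at a maximum point $(\rho_0,\omega_0)$ of $\kappa\Phi_q$. Suppose that $u$ is global and satisfies \eqref{B2} with $\nu=10^{-5}$; we may enlarge $A$. By Proposition~\ref{prop:E} and continuity, $u$ stays in $H^4$ and satisfies \eqref{B1}. So all of Section~\ref{sec:tech} applies for all time.

Let $\psi\ge0$ be smooth and equal to $1$ near the point $(t,x)=(1,\omega_0)$. Choose its support so small that $\kappa(x/|x|)>0$ on it. Put $\psi_T=\psi(t/T,x/T)^3$, and test \eqref{div} against $\psi_T$. Since $|H(u)|\lesssim|u|$, Young's inequality gives
\[
\iint\psi_T(Q+|u|^3)\le CT^{-2}\iint|u|\psi_T^{1/3}\le\iint\psi_T|u|^3+CT .
\]
Hence $\iint\psi_TQ\lesssim T$.

On the other hand, $\int_{q\ge t^\delta}|Q|\,dx\lesssim\e^2$ by \eqref{S1}. For $q\le t^\delta$ we have $r^2Q=2\kappa w^2+O(\e^2t^{-1/2})$ by \eqref{first}, and $\kappa>0$ on the support of $\psi_T$. We apply Lemma~\ref{lem:rate} with $\theta=\lambda/2$ near $(\rho_0,\omega_0)$ and obtain
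\[
\iint\psi_TQ\ge c\,\e^2T^{1+\lambda\e/2}-CT .
\]
The two bounds contradict each other as $T\to\infty$.
\end{proof}

\end{document}
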